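\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cond}[theo]{Condition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ls}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\TV}{\mathrm{TV}}

\title[Cutoff for spin systems]{Distance to stationarity and cutoff for spin systems with a Dobrushin condition or an absorbed Bernstein dual}
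\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how a spin system on a large finite set approaches stationarity, assuming that its update probabilities are bounded below. We show that the total variation distance falls from $1-\delta$ to $\delta$ within time $O(\log(1/\delta))$, from every initial state and uniformly in the number of sites, in two situations. The first is Dobrushin's condition, with no restriction on the interaction graph. The second concerns graphs of bounded degree, and asks that the Bernstein dual be absorbed in a first moment sense. Reversibility is not needed.
It follows that the Ising model has cutoff on every graph of maximal degree $\Delta$ when $\Delta\tanh\beta\le\kappa<1$. This determines the optimal constant in the universality theorem of Lubetzky and Sly. It also follows that a monotone spin system on the torus of side $\ell$ has cutoff as soon as it mixes in time $o(\ell/\log \ell)$. The main step turns contraction in Hamming distance into a dimension-free $L^2$ gradient estimate.
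\end{abstract}

\textbf{Keywords:} Bernstein duality; distance to stationarity; cutoff; Glauber dynamics; Dobrushin's condition; local Poincar\'e inequality

\section{Introduction}

A sequence of Markov chains has \emph{cutoff} if the distance to stationarity drops from nearly one to nearly zero during a period, the \emph{window}, that is negligible compared with the mixing time. For Glauber dynamics on $n$ sites, each updated at rate one, cutoff is expected to accompany mixing in time $O(\log n)$. For the Ising model on transitive graphs this is a conjecture of Levin, Luczak and Peres \cite{LLP}, who proved cutoff on the complete graph at high temperature.

The main progress is due to Lubetzky and Sly. They proved cutoff on lattices, and on graphs of subexponential growth, for reversible systems under strong spatial mixing or log-Sobolev assumptions \cite{LS13,LS14}. For the zero-field Ising ferromagnet they obtained a bounded window on tori for all $\beta<\beta_c$ \cite{LS16}. They also obtained it on an arbitrary graph of maximal degree $\Delta$ when $\beta<\kappa_0/\Delta$, where $\kappa_0$ is a small absolute constant \cite{LS17}.

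A second line of work uses curvature. The criterion of Salez \cite{Salez} covers chains that contract in Wasserstein distance, but it needs a wider separation between mixing and relaxation times than spin systems provide. The later criteria of Pedrotti and Salez \cite{PS25,PS26} do apply to spin systems with non-negative Bakry--\'Emery curvature. That is an $L^2$ property, verified for Glauber-type dynamics under smallness assumptions on the interaction. To our knowledge, two basic questions have remained open.
\begin{enumerate}
\item Dobrushin's condition \cite{Dob} is the standard sufficient condition for mixing in time $O(\log n)$. Does it imply cutoff on every graph? In particular, can $\kappa_0$ be any number less than one?
\item For monotone systems on tori, does rapid mixing by itself imply cutoff, without reversibility or strong spatial mixing?
\end{enumerate}
We answer both affirmatively, with a bounded window, for systems whose update probabilities are bounded below.

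One of our hypotheses resembles an idea of Cordero and V\'echambre \cite{CV}. For processes on $[0,1]$, they bound the distance to stationarity by the probability that a Bernstein dual \cite{CHS} has not been absorbed. This replaces a comparison of two trajectories by a question about one dual trajectory. A spin system also has such a dual, but the resulting bound cannot detect cutoff. Already for independent uniform spins, the dual is absorbed at time $\log n$ while mixing occurs at time $\frac12\log n$. Our absorption condition instead concerns the \emph{differences} between neighbouring Bernstein coefficients, which control the gradient of the semigroup.

The difficulty is that a surviving difference is seen in an atypical configuration. Comparing that configuration with a typical one costs a factor $C^k$, where $k$ is the number of altered spins, and this cost can outweigh the probability of survival. We replace the gradient by an upper envelope for which the cost is only $e^{\theta k}$, with $\theta$ as small as we like. Absorption makes the envelope contract. We then remove the envelope by a Harnack inequality, which pays the large cost only when two coupled copies are at their closest.

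The outcome is a gradient estimate of Bakry--\'Emery type with a constant prefactor. For diffusions, related estimates without a convexity assumption appear in \cite{Mon}, and Harnack inequalities with powers go back to Wang \cite{Wang}. The passage from a local Poincar\'e inequality to a bounded window is due to Pedrotti and Salez \cite{PS26}; we reproduce their argument. The finite-size argument on tori is in the spirit of Holley \cite{Holley}.

We do not prove the conjecture of \cite{LLP} for all transitive graphs (see Remark~\ref{rem:gap}), and we do not treat hard constraints.

The results are stated in Section~\ref{S2}. Section~\ref{S3} proves the gradient estimate, Section~\ref{S4} derives cutoff from it, and Section~\ref{S5} deals with the applications. Appendix~\ref{App} records the facts about the graphical construction that we use.

\section{Preliminaries and main results}\label{S2}

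\subsection{Notation}
Let $V$ be a set of $n\ge2$ sites, let $S=\{1,\dots,q\}$ with $q\ge2$, and let $\Omega=S^V$. The configuration $x^{v,a}$ is $x$ with the spin at $v$ set to $a$. We write $x\sim_i y$ if $x$ and $y$ agree outside $i$. The set where $x$ and $y$ disagree is $D(x,y)$, and $\rho(x,y)=|D(x,y)|$. For $f:\Omega\to\R$, put
\[
\nabla_vf(x)=\max_{a\in S}|f(x^{v,a})-f(x)|,\qquad \Gamma f=\sum_{v\in V}(\nabla_vf)^2 .
\]
For a non-negative matrix $A$, let $\|A\|_*$ be the largest of its row and column sums. This norm is submultiplicative. By Schur's test, it bounds the norm of $A$ on every $\ell^p(V)$.

\subsection{Spin systems and their Bernstein dual}
\begin{defi}[Spin system]
Fix $\epsilon>0$. A \emph{spin system} is a Markov chain $X$ on $\Omega$ with generator
\[
Lf(x)=\sum_{v\in V}\sum_{a\in S}p_v(x,a)\big(f(x^{v,a})-f(x)\big),
\]
where each $p_v(x,\cdot)$ is a probability vector with all entries at least $\epsilon$. Its semigroup is $(P_t)$ and its stationary distribution is $\pi$. It is \emph{monotone} if each $p_v(x,\cdot)$ is stochastically non-decreasing in $x$.
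\end{defi}

Any single-site dynamics with rates bounded above and below has this form after a linear time change. The influence of site $i$ on site $j$ is
\[
R(i,j)=\max_{x\sim_iy}\|p_j(x,\cdot)-p_j(y,\cdot)\|_{\TV}.
\]
Our first assumption is Dobrushin's condition, imposed on both rows and columns.

\begin{cond}[Dobrushin]\label{condD}
$\|R\|_*\le\kappa<1$.
\end{cond}

For the second, let $V$ carry a graph of maximal degree at most $\Delta$, and let $N(v)$ consist of $v$ and its neighbours. Suppose we have maps $\phi_v:\Omega\times[0,1]\to S$ such that $\phi_v(x,u)$ depends on $x$ only through $N(v)$, and has law $p_v(x,\cdot)$ when $u$ is uniform. Give each site a rate-one Poisson clock whose rings carry independent uniform marks. At a ring of $v$ with mark $u$, replace $x_v$ by $\phi_v(x,u)$. Composing the updates in $[0,t]$ gives a random map $\Phi_t:\Omega\to\Omega$, and $(\Phi_tx)_{t\ge0}$ is the spin system started from $x$.

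A function $f$ on $\Omega$ is the coefficient vector of the Bernstein polynomial
\[
H(z,f)=\sum_{x\in\Omega}f(x)\prod_{v\in V}z_v(x_v),
\]
whose variables $z_v$ are probability vectors on $S$. If the initial spins are independent with laws $z_v$, then
\[
\E[f(X_t)]=\E[H(z,f\circ\Phi_t)].
\]
Reading the rings backwards shows that $f\circ\Phi_t$ has the time-$t$ law of a Markov chain on coefficient vectors. Each step of this chain is a linear contraction for the supremum norm. This is the multi-site form of the Bernstein dual of \cite{CHS,CV}, and it is absorbed when the coefficient vector becomes constant. For the dual started from the spin at $j$, we measure how far the coefficients are from constant in direction $i$ by
\[
K_t(i,j)=\max_{x\sim_iy}\P\big((\Phi_tx)_j\ne(\Phi_ty)_j\big).
\]

\begin{cond}[Absorption]\label{condA}
The system has a construction as above, and $\|K_T\|_*\le\kappa<1$ for some $T>0$.
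\end{cond}

If the construction is invariant under a transitive group, the row and column sums of $K_T$ coincide. It then suffices that $x\mapsto(\Phi_Tx)_j$ depend, on average, on at most $\kappa$ spins.

From now on, $c$ and $C$ denote positive constants that may change from line to line. They depend only on $(\epsilon,\kappa)$ under Condition~\ref{condD}, and only on $(\epsilon,\kappa,\Delta,T)$ under Condition~\ref{condA}. Note that $q\le1/\epsilon$.

\subsection{Gradient estimate and distance to stationarity}
\begin{theo}[Gradient estimate]\label{th:grad}
Assume Condition~\ref{condD} or Condition~\ref{condA}. For all $f:\Omega\to\R$ and $t\ge0$,
\[
\Gamma(P_tf)\le Ce^{-ct}\,P_t(\Gamma f).
\]
\end{theo}

For $\delta\in(0,1)$, define
\[
t_x(\delta)=\inf\{t\ge0:\|P_t(x,\cdot)-\pi\|_{\TV}\le\delta\},\qquad \tmix(\delta)=\max_{x\in\Omega}t_x(\delta),
\]
and write $\tmix=\tmix(1/4)$.

\begin{theo}[Bounded window]\label{th:window}
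Assume Condition~\ref{condD} or Condition~\ref{condA}.
\begin{enumerate}
\item For every $x\in\Omega$ and $\delta\in(0,1/2)$,
\[
t_x(\delta)-t_x(1-\delta)\le C\log(1/\delta).
\]
The same bound holds for $\tmix(\delta)-\tmix(1-\delta)$.
\item We have $\tmix\le C\log n$. If the system is reversible or monotone, then also $\tmix\ge c\log n-C$.
\end{enumerate}
\end{theo}

Thus a sequence of such systems with fixed parameters has cutoff with a bounded window whenever its mixing time diverges. In the reversible and monotone cases, this happens as soon as $n\to\infty$.

\subsection{Applications}
\subsubsection{Ising models on arbitrary graphs}
Here we relabel the spins as $\pm1$. Let
\[
\pi(x)\propto\exp\Big(\sum_{\{i,j\}}J_{ij}x_ix_j+\sum_ih_ix_i\Big),
\]
with real couplings and fields. In the heat-bath dynamics, $p_v(x,\cdot)$ is the conditional law under $\pi$ of the spin at $v$ given the other spins.

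\begin{theo}\label{th:ising}
Fix $\kappa<1$ and $h_*<\infty$. Any sequence of Ising models with $n\to\infty$,
\[
\max_j\sum_{i\ne j}\tanh|J_{ij}|\le\kappa\qquad\text{and}\qquad\max_i|h_i|\le h_*,
\]
has heat-bath mixing time of order $\log n$, and has cutoff with a bounded window.
\end{theo}

This includes inverse temperature $\beta$ on any graph of maximal degree $\Delta$ with $\Delta\tanh\beta\le\kappa$, where $\Delta$ may grow with $n$. The threshold $1$ cannot be improved, since there is no cutoff on the complete graph with $J_{ij}=1/n$ and $h=0$ \cite{DLP}.

\begin{remark}\label{rem:gap}
For fixed $\Delta$, the ferromagnet mixes in time $O(\log n)$ on every graph in the slightly larger range $(\Delta-1)\tanh\beta<1$ \cite{MS}, and a particular graph may mix rapidly beyond that range. Condition~\ref{condA} would give cutoff in these cases. We do not know how to deduce it from rapid mixing on graphs of exponential growth.
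\end{remark}

\subsubsection{Monotone systems on tori}
Consider translation-invariant monotone update probabilities on $\Z^d$, where $p_v$ depends only on the spins in $v+[-r,r]^d$. Take $\phi_v(x,\cdot)$ to be the quantile function of $p_v(x,\cdot)$, so that $\Phi_t$ preserves the order. Let $m_t$ be the probability that the systems on $\Z^d$ started from the largest and the smallest configuration differ at the origin at time $t$. Let $\tmix^{(\ell)}$ be the mixing time on $(\Z/\ell\Z)^d$.

\begin{theo}\label{th:torus}
The following statements are equivalent.
\begin{enumerate}
\item[(i)] $\liminf_{\ell\to\infty}\tmix^{(\ell)}\,\ell^{-1}\log\ell=0$.
\item[(ii)] $\liminf_{t\to\infty}t^dm_t=0$.
\item[(iii)] As $\ell\to\infty$, $\tmix^{(\ell)}$ is of order $\log\ell$ and there is cutoff with a bounded window.
\end{enumerate}
\end{theo}

\begin{cor}\label{cor}
Statement \textup{(iii)} holds in every dimension for:
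\begin{enumerate}
\item the heat-bath dynamics of the nearest-neighbour Ising ferromagnet, at any temperature and with any constant field $h\ne0$;
\item the contact process with any infection rate and positive rates of recovery and of spontaneous infection.
\end{enumerate}
\end{cor}

\section{From absorption to a gradient estimate}\label{S3}

Throughout this section one of the two conditions holds. In both cases $\|R\|_*\le C$. We couple two copies $X,Y$ of the system using the same clocks. Under Condition~\ref{condD}, each update uses an optimal coupling of the two update laws. Under Condition~\ref{condA}, we take $(X_t,Y_t)=(\Phi_tx,\Phi_ty)$. Let $\Ls$ be the generator of the pair, and write $\rho_t=\rho(X_t,Y_t)$.

\subsection{The distance between two copies}
\begin{lemme}\label{lem:exp}
There are constants $T_1,\lambda_1>0$ such that, for all $x,y\in\Omega$ and $\lambda\in[0,\lambda_1]$,
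\begin{equation}\label{eq:exp}
\E_{x,y}\big[e^{2\lambda\rho_{T_1}}\big]\le e^{\lambda\rho(x,y)}.
\end{equation}
Moreover, $\E_{x,y}[\rho_t]\le Ce^{-ct}\rho(x,y)$. Under Condition~\ref{condD}, we also have $\E_{x,y}[e^{2\lambda\rho_t}]\le e^{2\lambda\rho(x,y)}$ for all $t\ge0$. Under Condition~\ref{condA}, $\|K_{T_1}\|_*\le\kappa$.
\end{lemme}

\begin{proof}
We first find a function $\Psi$ on $\Omega^2$ such that
\begin{equation}\label{eq:Psi}
c\rho\le\Psi\le C\rho,\qquad \Ls\Psi\le-c\rho,\qquad|\delta_v\Psi|\le C,\qquad\sum_v\E|\delta_v\Psi|\le C\rho,
\end{equation}
where $\delta_v\Psi$ is the random change of $\Psi$ caused by an update at $v$.

Under Condition~\ref{condD}, take $\Psi=\rho$. An update at $j$ leaves a disagreement there with probability at most $\sum_{i\in D(x,y)}R(i,j)$. These bounds add up to at most $\kappa\rho(x,y)$, which gives \eqref{eq:Psi}.

Under Condition~\ref{condA}, let $\psi_u(x,y)=\E[\rho(\Phi_ux,\Phi_uy)]$ and $\Psi=\int_0^T\psi_u\,\dd u$. Each $\psi_u$ satisfies the triangle inequality. Changing one spin at a time, we get $\psi_T\le\kappa\rho$, and also $\psi_u\le C\rho$ for $u\le T$ by Lemma~\ref{lem:cones}(3). A disagreement lasts at least until its clock rings, so $\psi_u\ge e^{-u}\rho$. As $\Ls\Psi=\psi_T-\rho$, the first three bounds in \eqref{eq:Psi} follow.

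For the last bound, let $U=\bigcup_{i\in D(x,y)}N(i)$. All disagreements lie in $U$, both before and after one update. Let $B^j_u$ be as in Appendix~\ref{App}. An update at $v$, made before $\Phi_u$ is applied, can change whether the two images agree at $j$ only if $B^j_u$ contains $v$ and meets $U$. By Lemma~\ref{lem:cones}(1) and the Cauchy--Schwarz inequality, for $u\le T$,
\[
\sum_v\E|\delta_v\psi_u|\le\sum_{i\in U}\sum_j\E\big[|B^j_u|\,\one_{\{i\in B^j_u\}}\big]\le C\sum_{i\in U}\sum_jw_T(\dist(i,j))^{1/2}\le C\rho(x,y).
\]
This proves \eqref{eq:Psi}, and with it the bound on $\E[\rho_t]$.

Since $e^z\le1+z+z^2$ for $|z|\le1$, \eqref{eq:Psi} provides constants $\lambda_0,c_0>0$ such that
\[
\Ls e^{\lambda\Psi}\le-c_0\lambda\Psi e^{\lambda\Psi},\qquad0\le\lambda\le\lambda_0.
\]
This gives the extra claim under Condition~\ref{condD}. In both cases it shows that $\E[\exp(\lambda e^{c_0t}\Psi(X_t,Y_t))]$ is non-increasing in $t$ as long as $\lambda e^{c_0t}\le\lambda_0$. As $\Psi$ is comparable to $\rho$, we obtain \eqref{eq:exp} by taking $T_1$ large and then $\lambda_1$ small.

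Under Condition~\ref{condA}, choose $T_1$ to be a multiple of $T$. The Markov property, applied one disagreement at a time, gives $K_{s+t}\le K_sK_t$ entrywise. Hence $\|K_{T_1}\|_*\le\kappa$.
\end{proof}

\subsection{Contraction of the envelope}
For $\theta>0$ and $g\ge0$, define the upper envelope
\[
\overline g(x)=\max_{y\in\Omega}e^{-\theta\rho(x,y)}g(y).
\]
Then $g\le\overline g$ and
\begin{equation}\label{eq:lip}
\overline g(y)\le e^{\theta\rho(x,y)}\,\overline g(x).
\end{equation}
Set $\overline\Gamma f=\sum_v\big(\overline{\nabla_vf}\big)^2$.

\begin{prop}\label{prop:contr}
There are constants $\theta\in(0,\lambda_1/3]$ and $\kappa_1<1$ such that
\[
\overline\Gamma(P_{T_1}f)\le\kappa_1\,P_{T_1}(\overline\Gamma f)\qquad\text{for all }f.
\]
\end{prop}

In both proofs we write $g_j=\overline{\nabla_jf}$, fix $y\sim_iy'$, and let $(Y,Y')$ be the coupled process started from $(y,y')$.

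\begin{proof}[Proof under Condition~\ref{condA}]
Write $t=T_1$ and $\|g\|=(P_tg^{3/2}(y))^{2/3}$. Let $E_j$ be the event $\{Y_t(j)\ne Y'_t(j)\}$. We use the forward sets $F^U_t$ and the events $W^j_t(k)$ of Appendix~\ref{App}.

Pass from $Y_t$ to $Y'_t$ one disagreement at a time. All disagreements lie in $F^{\{i\}}_t$, so \eqref{eq:lip} gives
\begin{equation}\label{eq:sum}
|P_tf(y')-P_tf(y)|\le\sum_j\E\big[\one_{E_j}\,e^{\theta|F^{\{i\}}_t|}\,g_j(Y_t)\big].
\end{equation}
Fix an integer $k\ge1$ and split $E_j$ into $E_j\cap W^j_t(k)$ and $E'_j=E_j\setminus W^j_t(k)$.

The first part is contained in $W^j_t(k\vee\dist(i,j))$. Apply H\"older's inequality with exponents $6,6,3/2$, together with Lemma~\ref{lem:cones}. For small $\theta$, this part contributes at most
\[
2\,w_t\big(k\vee\dist(i,j)\big)^{1/6}\,\|g_j\|
\]
to the $j$th term of \eqref{eq:sum}.

The event $E'_j$ is empty unless $\dist(i,j)<k$. It is determined by the rings and marks in the ball $U$ of radius $k$ around $j$. Let $\widetilde Y$ be the process started from $y$ after these have been resampled independently. Then $\widetilde Y_t$ has the law of $Y_t$, is independent of $E'_j$, and satisfies $\rho(Y_t,\widetilde Y_t)\le|F^U_t|$. With $M=|F^{\{i\}}_t|+|F^U_t|$, the contribution of $E'_j$ is therefore at most
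\[
\E\big[\one_{E'_j}\,e^{\theta M}g_j(\widetilde Y_t)\big]\le\Big(\P(E'_j)+\E\big[(e^{\theta M}-1)^3\big]^{1/3}\Big)\|g_j\|\le\big(K_t(i,j)+\eta\big)\|g_j\|.
\]
Here $\eta=\eta(k,\theta)$ tends to $0$ as $\theta\to0$ for fixed $k$, by Lemma~\ref{lem:cones}(3).

Maximising over $y'$, we obtain $\nabla_iP_tf(y)\le\sum_j\widetilde K(i,j)\|g_j\|$, where
\[
\widetilde K(i,j)=K_t(i,j)+\eta\,\one_{\{\dist(i,j)<k\}}+2\,w_t\big(k\vee\dist(i,j)\big)^{1/6}.
\]
With $b=\Delta+1$,
\[
\|\widetilde K\|_*\le\kappa+\eta b^k+2\sum_{m\ge0}b^m\,w_t(k\vee m)^{1/6}.
\]
The function $w_t$ decays faster than any exponential. Choosing first $k$ large and then $\theta$ small, we get $\|\widetilde K\|_*\le(1+\kappa)/2$.

Finally, fix $x$ and couple the processes started from $x$ and $y$. By \eqref{eq:lip}, H\"older's inequality and \eqref{eq:exp},
\[
\|g_j\|\le\E_{x,y}\big[e^{6\theta\rho_t}\big]^{1/6}\big(P_tg_j^2(x)\big)^{1/2}\le e^{\theta\rho(x,y)}\big(P_tg_j^2(x)\big)^{1/2}.
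\]
Multiplying by $e^{-\theta\rho(x,y)}$ and maximising over $y$ yields
\begin{equation}\label{eq:vec}
\overline{\nabla_iP_tf}(x)\le\sum_j\widetilde K(i,j)\big(P_tg_j^2(x)\big)^{1/2}.
\end{equation}
Schur's test completes the proof.
\end{proof}

\begin{proof}[Proof under Condition~\ref{condD}]
We prove \eqref{eq:vec} for a short time $\tau$, up to an error $O(\tau^2)$. The error may depend on $n$ and $\|f\|_\infty$, and it will vanish in the limit.

Initially $|f(y')-f(y)|\le g_i(y)$. After one update at $j\ne i$, we have
\[
|f(Y')-f(Y)|\le g_i(Y)+\one_{\{Y(j)\ne Y'(j)\}}\,e^{2\theta}g_j(y),
\]
and the indicator has mean at most $R(i,j)$. After one update at $i$, the mean of $|f(Y')-f(Y)|$ is at most $R(i,i)e^\theta g_i(y)$, whereas $g_i(Y)\ge e^{-\theta}g_i(y)$. Comparing the first-order expansions of $\E|f(Y'_\tau)-f(Y_\tau)|$ and $\E[g_i(Y_\tau)]$ gives
\[
\nabla_iP_\tau f(y)\le P_\tau g_i(y)+\tau\Big(-e^{-\theta}g_i(y)+e^{2\theta}\sum_jR(i,j)g_j(y)\Big)+O(\tau^2).
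\]
Since $g_j=P_\tau g_j+O(\tau)$, the right-hand side equals $\sum_j\widetilde K(i,j)P_\tau g_j(y)+O(\tau^2)$, where
\[
\widetilde K=(1-\tau e^{-\theta})I+\tau e^{2\theta}R.
\]
For a small constant $\theta$ and all $\tau\le1$, this matrix is non-negative and $\|\widetilde K\|_*\le1-c\tau$.

By \eqref{eq:lip}, the Cauchy--Schwarz inequality and Lemma~\ref{lem:exp},
\[
P_\tau g_j(y)\le e^{\theta\rho(x,y)}\big(P_\tau g_j^2(x)\big)^{1/2}.
\]
As in the previous proof, it follows that
\[
\overline\Gamma(P_\tau f)\le(1-c\tau)P_\tau(\overline\Gamma f)+O(\tau^2).
\]
Take $\tau=T_1/m$, iterate $m$ times, and let $m\to\infty$. This gives the claim with $\kappa_1=e^{-cT_1}$.
\end{proof}

\subsection{Removing the envelope}
Fix $\theta$ as in Proposition~\ref{prop:contr}. We need a crude gradient bound and a Harnack inequality whose cost per altered spin is only $e^\theta$.

\begin{lemme}\label{lem:crude}
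Let $p\in\{3/2,2\}$. There are non-negative matrices $A_t$, with $\|A_t\|_*\le Ce^{Ct}$, such that for all $f$, $j$ and $t\ge0$,
\[
(\nabla_jP_tf)^p\le\sum_lA_t(j,l)\,P_t\big((\nabla_lf)^p\big).
\]
\end{lemme}

\begin{proof}
Write $F=P_tf$ and fix $j$. Define the vector
\[
u(x)=\big(F(x^{j,a})-F(x^{j,a'})\big)_{a,a'\in S}.
\]
Let $\varphi(u)=\sum_{a,a'}|u_{aa'}|^p$ and $h_j=\varphi(u)$. Then $(\nabla_jF)^p\le h_j\le C(\nabla_jF)^p$.

We compute $\partial_tu$ from $\partial_tF=LF$. Updates at $j$ contribute at most $2h_j^{1/p}$ to each coordinate. They contribute nothing to $Lh_j$, because $h_j$ does not depend on the spin at $j$.

Now fix $l\ne j$ and $e\in S$, and put $x'=x^{l,e}$. The move that sets the spin at $l$ to $e$ contributes
\[
p_l(x,e)\big(u(x')-u(x)\big)+\xi
\]
to $\partial_tu(x)$. The error $\xi$ comes from replacing each $p_l(x^{j,a},e)$ by $p_l(x,e)$, which changes it by at most $R(j,l)$. Moreover,
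\[
|F((x')^{j,a})-F(x^{j,a})|\le h_l(x)^{1/p}+h_j(x)^{1/p}+h_j(x')^{1/p}.
\]
Hence the contribution of this move to $(\partial_t-L)h_j(x)$ is at most
\begin{equation}\label{eq:move}
-p_l(x,e)\,G+CR(j,l)\,h_j(x)^{1-1/p}\Big(h_l(x)^{1/p}+h_j(x)^{1/p}+h_j(x')^{1/p}\Big),
\end{equation}
where
\[
G=\varphi(u(x'))-\varphi(u(x))-\varphi'(u(x))\cdot\big(u(x')-u(x)\big).
\]
By convexity $G\ge0$, and by Young's inequality $G\ge\frac12h_j(x')-Ch_j(x)$. As $R(j,l)\le1$, we have $p_l(x,e)G\ge\epsilon R(j,l)G$. A second use of Young's inequality absorbs the term involving $h_j(x')$, and bounds \eqref{eq:move} by $CR(j,l)(h_j(x)+h_l(x))$. Summing over $l$ and $e$,
\[
(\partial_t-L)h_j\le Ch_j+C\sum_lR(j,l)h_l.
\]
Gr\"onwall's inequality, applied to the vector $s\mapsto(P_{t-s}h_j(s))_j$, gives the claim with $A_t=Ce^{Ct(I+R)}$.
\end{proof}

\begin{lemme}\label{lem:harn0}
For all $t\ge1$, $g\ge0$ and $x,y\in\Omega$,
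\[
P_tg(y)\le C^{\rho(x,y)}\big(P_tg^{7/6}(x)\big)^{6/7}.
\]
\end{lemme}

\begin{proof}
By the semigroup property and Jensen's inequality, it is enough to take $t=1$. Let $D=D(x,y)$ and $k=|D|$. Define an auxiliary system $\widetilde P$ as follows. Sites in $D$ are resampled uniformly at rate one. Every other site is updated as before, except that it reads the spins in $D$ as being those of $x$.

In this system the spins in $D$ evolve independently of each other and of all other spins. Each of them has any given value at time one with probability at least $1/(2q)$. Therefore
\begin{equation}\label{eq:aux}
\widetilde P_1(y,\cdot)\le(2q)^k\,\widetilde P_1(x,\cdot).
\end{equation}

The rates $\alpha$ and $\widetilde\alpha$ of a given jump in the two systems both lie in $[\epsilon,1]$. At a site $l\notin D$ they differ by at most $\sum_{i\in D}R(i,l)$. Thus, in every state, $\sum|\alpha-\widetilde\alpha|\le Ck$, where the sum is over all possible jumps.

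Let $Z_s$ be the density of the original path law on $[0,s]$ with respect to the auxiliary one, from any common starting point. For real $m$, the process
\[
Z_s^m\exp\Big(-\int_0^s\sum\widetilde\alpha\Big[(\alpha/\widetilde\alpha)^m-1-m(\alpha/\widetilde\alpha-1)\Big]\dd u\Big)
\]
is a martingale under the auxiliary law. It follows that $\widetilde\E[Z_1^m]\le C_m^k$. With $p=\sqrt{7/6}$, H\"older's inequality gives
\[
P_1g(y)\le C^k\big(\widetilde P_1g^p(y)\big)^{1/p},\qquad \widetilde P_1g^p(x)\le C^k\big(P_1g^{p^2}(x)\big)^{1/p}.
\]
Combining these bounds with \eqref{eq:aux} proves the lemma.
\end{proof}

The next lemma improves the constant $C$ to $e^\theta$.

\begin{lemme}\label{lem:harn}
There is a constant $s_0$ such that, for all $s\ge s_0$, $g\ge0$ and $x,y\in\Omega$,
\[
P_sg(y)\le2e^{\theta\rho(x,y)}\big(P_sg^{4/3}(x)\big)^{3/4}.
\]
\end{lemme}

\begin{proof}
Couple the processes started from $x$ and $y$. By \eqref{eq:exp}, the sequence
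\[
\exp\Big(\theta\rho_{mT_1}+\theta\sum_{l=1}^m\rho_{lT_1}\Big),\qquad m\ge0,
\]
is a supermartingale. Fix $m\ge1$ and let $J=\min_{1\le l\le m}\rho_{lT_1}$. Then
\[
\P(J\ge k)\le e^{\theta\rho(x,y)-\theta km}.
\]
Let $s\ge mT_1+1$. Let $\tau_k$ be the first time in $\{T_1,\dots,mT_1\}$ at which the distance is at most $k$, so that $\tau_k$ exists exactly when $J\le k$. The Markov property, Lemma~\ref{lem:harn0} and Jensen's inequality give
\[
\E\big[\one_{\{J\le k\}}g^{8/7}(Y_s)\big]\le C^k\,\E\Big[\one_{\{J\le k\}}\big(P_{s-\tau_k}g^{4/3}(X_{\tau_k})\big)^{6/7}\Big]\le C^k\big(P_sg^{4/3}(x)\big)^{6/7}.
\]
By H\"older's inequality,
\begin{align*}
P_sg(y)&\le\sum_{k\ge0}\P(J\ge k)^{1/8}\,\E\big[\one_{\{J\le k\}}g^{8/7}(Y_s)\big]^{7/8}\\
&\le e^{\theta\rho(x,y)}\big(P_sg^{4/3}(x)\big)^{3/4}\sum_{k\ge0}\big(Ce^{-\theta m/8}\big)^k.
\end{align*}
The constant $C$ does not depend on $m$. Choose $m$ with $Ce^{-\theta m/8}\le1/2$, and set $s_0=mT_1+1$.
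\end{proof}

\subsection{Proof of the gradient estimate}
\begin{proof}[Proof of Theorem~\ref{th:grad}]
For $t\le s_0$, the claim follows from Lemma~\ref{lem:crude} with $p=2$.

Let $s\in[s_0,s_0+T_1]$. Apply Lemma~\ref{lem:crude} with $p=3/2$ at the point $y$, and then Lemma~\ref{lem:harn} with $g=(\nabla_lf)^{3/2}$. We obtain
\[
\big(\nabla_jP_sf(y)\big)^{3/2}\le2e^{\theta\rho(x,y)}\sum_lA_s(j,l)\Big(P_s\big((\nabla_lf)^2\big)(x)\Big)^{3/4}.
\]
Multiply by $e^{-3\theta\rho(x,y)/2}$ and maximise over $y$. Schur's test on $\ell^{4/3}(V)$ then gives
\[
\overline\Gamma(P_sf)\le C\,P_s(\Gamma f).
\]
Every $t\ge s_0$ can be written as $kT_1+s$ with such an $s$. By Proposition~\ref{prop:contr},
\[
\Gamma(P_tf)\le\overline\Gamma(P_{kT_1}P_sf)\le\kappa_1^k\,P_{kT_1}\big(\overline\Gamma(P_sf)\big)\le C\kappa_1^k\,P_t(\Gamma f).\qedhere
\]
\end{proof}

\section{From the gradient estimate to cutoff}\label{S4}

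Let
\[
\Gamma_Lf(x)=\big(Lf^2-2fLf\big)(x)=\sum_{v,a}p_v(x,a)\big(f(x^{v,a})-f(x)\big)^2,
\]
so that $\epsilon\Gamma f\le\Gamma_Lf\le\Gamma f$. Differentiating $u\mapsto P_{t-u}((P_uf)^2)$ gives the classical identity
\[
P_tf^2-(P_tf)^2=\int_0^tP_{t-u}\big(\Gamma_L(P_uf)\big)\,\dd u.
\]
Theorem~\ref{th:grad} therefore provides a constant $\gamma>0$ such that
\begin{equation}\label{eq:poinc}
\gamma\Var_\mu(f)\le\mu(\Gamma_Lf)
\end{equation}
for every $\mu=P_t(x,\cdot)$. Letting $t\to\infty$ shows that \eqref{eq:poinc} also holds for $\mu=\pi$.

\begin{proof}[Proof of Theorem~\ref{th:window}]
(1) This is the argument of \cite{PS26}. Take $t>0$ with $\|P_t(x,\cdot)-\pi\|_{\TV}\le1-\delta$. Let $\nu$ be the measure $P_t(x,\cdot)\wedge\pi$, normalised to have mass one. Let $\mu$ be either $P_t(x,\cdot)$ or $\pi$. In both cases $\mu$ has full support and $\nu\le\mu/\delta$.

Put $\mu_u=\mu P_u$ and $h_u=\nu P_u/\mu_u$. By the forward equation and \eqref{eq:poinc},
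\[
\frac{\dd}{\dd u}\Var_{\mu_u}(h_u)=\mu_u\big(2h_uLh_u-Lh_u^2\big)=-\mu_u(\Gamma_Lh_u)\le-\gamma\Var_{\mu_u}(h_u).
\]
Since $\Var_\mu(h_0)\le1/\delta$, we get $\|\nu P_u-\mu_u\|_{\TV}\le\frac12(e^{-\gamma u}/\delta)^{1/2}$. Adding the bounds for the two choices of $\mu$ gives
\[
\|P_{t+u}(x,\cdot)-\pi\|_{\TV}\le(e^{-\gamma u}/\delta)^{1/2}.
\]
This is at most $\delta$ for $u=3\gamma^{-1}\log(1/\delta)$. Let $t$ decrease to $t_x(1-\delta)$ to obtain the first claim, and maximise over $x$ to obtain the second.

(2) The upper bound follows from $\E[\rho_t]\le Cne^{-ct}$, proved in Lemma~\ref{lem:exp}.

For the lower bound, let $t=\tmix$, and suppose that $\nabla_vg\le q$ for all $v$. By \eqref{eq:poinc}, $g$ has variance at most $Cn$ under both $P_t(x,\cdot)$ and $\pi$. These two laws are within $1/4$ in total variation, so Chebyshev's inequality gives
\begin{equation}\label{eq:means}
|P_tg(x)-\pi(g)|\le C\sqrt n\qquad\text{for all }x.
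\end{equation}

In the monotone case take $g(y)=\sum_vy_v$. Under the quantile coupling, the copies started from the two extreme configurations stay ordered, and they differ at every site that has not been updated. The corresponding values of $P_tg$ thus differ by at least $ne^{-t}$. Comparison with \eqref{eq:means} gives $t\ge\frac12\log n-C$.

In the reversible case let $\chi_{v,a}(y)=\one_{\{y_v=a\}}$ and $g_x=\sum_v\chi_{v,x_v}$. Stationarity implies $\pi(\chi_{v,a})\ge\epsilon$ for every $a$. So $\chi_{v,a}$ has variance at least $\epsilon^2$, and its Dirichlet form is at most $1$. The spectral theorem and Jensen's inequality yield
\[
\sum_x\pi(x)\big(P_tg_x(x)-\pi(g_x)\big)=\sum_{v,a}\operatorname{Cov}_\pi(\chi_{v,a},P_t\chi_{v,a})\ge n\epsilon^2e^{-t/\epsilon^2}.
\]
Together with \eqref{eq:means}, this gives $t\ge c\log n-C$.
\end{proof}

\section{Proofs of the applications}\label{S5}

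\begin{proof}[Proof of Theorem~\ref{th:ising}]
We have $p_j(x,+1)=\frac12\big(1+\tanh(h_j+\sum_{i\ne j}J_{ij}x_i)\big)$. Hence $R(j,j)=0$ and, for $i\ne j$,
\[
R(i,j)\le\tfrac12\sup_{u\in\R}\big|\tanh(u+J_{ij})-\tanh(u-J_{ij})\big|=\tanh|J_{ij}|.
\]
This bound is symmetric in $i$ and $j$, so Condition~\ref{condD} holds. The function $\operatorname{artanh}$ is superadditive on $[0,1)$, which gives $\sum_i|J_{ij}|\le\operatorname{artanh}\kappa$. Thus $\epsilon$ can be chosen in terms of $\kappa$ and $h_*$ alone. The dynamics is reversible, and Theorem~\ref{th:window} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:torus}]
Use the graph with $N(v)=v+[-r,r]^d$, and let $b=(2r+1)^d$. In this proof constants may depend on $r$ and $d$. Note that $w_t(k)\le e^{-k}$ when $k\ge e^2bt$.

Let $m_t^{(\ell)}$ be the analogue of $m_t$ on the torus, and let $k_\ell=\lfloor(\ell-1)/(2r)\rfloor$. Use the same clocks and marks on the ball of radius $k_\ell$ in the torus and in $\Z^d$. Lemma~\ref{lem:cones} gives
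\begin{equation}\label{eq:torus}
|m_t^{(\ell)}-m_t|\le w_t(k_\ell).
\end{equation}

(i)$\Rightarrow$(ii). Take $t=k_\ell/(e^2b)$, which is of order $\ell$. The largest total variation distance between two rows of $P_s$ is submultiplicative in $s$, and is at most $1/2$ at the mixing time. Since the two extreme copies are ordered,
\[
m_t^{(\ell)}\le q\,2^{-\lfloor t/\tmix^{(\ell)}\rfloor}.
\]
Along a subsequence given by (i), this is $o(\ell^{-d})$. Now use \eqref{eq:torus}.

(ii)$\Rightarrow$(iii). Every copy lies between the two extreme ones, so on the torus
\[
K_T(i,j)\le\min\big\{m_T^{(\ell)},\,w_T(\dist(i,j))\big\}.
\]
For $T\ge1$ it follows that
\[
\|K_T\|_*\le CT^dm_T^{(\ell)}+C\sum_{k\ge e^2bT}k^de^{-k}.
\]
By (ii) and \eqref{eq:torus}, there is a fixed $T$ for which this is at most $1/2$ for all large $\ell$. Condition~\ref{condA} then holds with parameters independent of $\ell$, and Theorem~\ref{th:window} gives (iii).

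The implication (iii)$\Rightarrow$(i) is immediate.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
In both cases we check that $m_t$ decays exponentially.

For $h\ne0$ and any $\beta$, Ott \cite{Ott} proved that the Ising ferromagnet on $\Z^d$ is weakly mixing. This means that the influence of the boundary condition on a spin decays exponentially in its distance to the boundary. Martinelli and Olivieri \cite{MO} proved that, for monotone Glauber dynamics, weak mixing implies $m_t\le Ce^{-ct}$.

For a monotone two-state system, $m_t$ is a difference of two expectations, so it may be computed in any monotone coupling. For the contact process, use the usual graphical construction and trace the possible sources of infection of the origin backwards in time. The two extreme copies can differ at the origin only if this set stays non-empty for time $t$ and meets no spontaneous infection. While it is non-empty, it meets one at a rate bounded below. Hence $m_t\le e^{-ct}$.
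\end{proof}

\appendix
\section{Some facts about the graphical construction}\label{App}

Let $b=\Delta+1$, so that a ball of radius $k$ has at most $b^k$ sites. A \emph{chain} of length $k\ge0$ from $i$ to $j$ in $[0,t]$ consists of sites $i=v_0,\dots,v_k=j$ with $v_{l-1}\in N(v_l)$, together with increasing ring times in $[0,t]$ of $v_1,\dots,v_k$. Define
\begin{itemize}
\item $B^j_t$, the set of sites from which there is a chain to $j$;
\item $F^U_t$, the set of sites to which there is a chain from $U\subset V$;
\item $W^j_t(k)$, the event that some chain of length $k$ ends at $j$.
\end{itemize}
Put $w_t(k)=(bt)^k/k!$ and $w_t(\infty)=0$.

\begin{lemme}\label{lem:cones}
\begin{enumerate}
\item We have $\P(W^j_t(k))\le w_t(k)$ and $\{i\in B^j_t\}\subset W^j_t(\dist(i,j))$. Moreover, $\E[|B^j_t|^2]^{1/2}\le\sum_{k\ge0}b^kw_t(k)^{1/2}$.
\item The spin $(\Phi_tx)_j$ depends on $x$ only through $B^j_t$. The event $W^j_t(k)$ is determined by the rings within distance $k$ of $j$. Outside this event, the map $x\mapsto(\Phi_tx)_j$ is determined by those rings and their marks.
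\item Two copies whose initial spins, rings and marks agree outside $U$ agree outside $F^U_t$ at time $t$. The size of $F^U_t$ is stochastically dominated by a sum of $|U|$ independent geometric variables of mean $e^{bt}$.
\end{enumerate}
\end{lemme}

\begin{proof}
The expected number of chains of length $k$ ending at $j$ is at most $w_t(k)$, and the last $k$ steps of a longer chain form a chain of length $k$. This gives the first two claims in (1). The third follows from $|B^j_t|\le\sum_{k\ge0}b^k\one_{W^j_t(k)}$.

An update at $v$ reads only $N(v)$. Induction over the updates therefore gives (2) and the first claim in (3). Finally, $F^U_t$ gains one site at a time, at rate at most $b|F^U_t|$. Its size is thus dominated by a Yule process of rate $b$ started from $|U|$ individuals.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CHS} F.~Cordero, S.~Hummel and E.~Schertzer. General selection models: Bernstein duality and minimal ancestral structures. \emph{Ann. Appl. Probab.} 32, 2022.
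\bibitem{CV} F.~Cordero and G.~V\'echambre. Distance to stationarity and open set recurrence for ergodic processes on the unit interval with a Bernstein or a Siegmund dual. arXiv preprint, 2025.
\bibitem{DLP} J.~Ding, E.~Lubetzky and Y.~Peres. The mixing time evolution of Glauber dynamics for the mean-field Ising model. \emph{Comm. Math. Phys.} 289, 2009.
\bibitem{Dob} R.~L. Dobrushin. Prescribing a system of random variables by conditional distributions. \emph{Theory Probab. Appl.} 15, 1970.
\bibitem{Holley} R.~Holley. Possible rates of convergence in finite range, attractive spin systems. \emph{Contemp. Math.} 41, 1985.
\bibitem{LLP} D.~A. Levin, M.~J. Luczak and Y.~Peres. Glauber dynamics for the mean-field Ising model: cut-off, critical power law, and metastability. \emph{Probab. Theory Related Fields} 146, 2010.
\bibitem{LS13} E.~Lubetzky and A.~Sly. Cutoff for the Ising model on the lattice. \emph{Invent. Math.} 191, 2013.
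\bibitem{LS14} E.~Lubetzky and A.~Sly. Cutoff for general spin systems with arbitrary boundary conditions. \emph{Comm. Pure Appl. Math.} 67, 2014.
\bibitem{LS16} E.~Lubetzky and A.~Sly. Information percolation and cutoff for the stochastic Ising model. \emph{J. Amer. Math. Soc.} 29, 2016.
\bibitem{LS17} E.~Lubetzky and A.~Sly. Universality of cutoff for the Ising model. \emph{Ann. Probab.} 45, 2017.
\bibitem{MO} F.~Martinelli and E.~Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region. I. The attractive case. \emph{Comm. Math. Phys.} 161, 1994.
\bibitem{Mon} P.~Monmarch\'e. Wasserstein contraction and Poincar\'e inequalities for elliptic diffusions with high diffusivity. \emph{Ann. H. Lebesgue} 6, 2023.
\bibitem{MS} E.~Mossel and A.~Sly. Exact thresholds for Ising--Gibbs samplers on general graphs. \emph{Ann. Probab.} 41, 2013.
\bibitem{Ott} S.~Ott. Weak mixing and analyticity of the pressure in the Ising model. \emph{Comm. Math. Phys.} 377, 2020.
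\bibitem{PS25} F.~Pedrotti and J.~Salez. A new cutoff criterion for non-negatively curved chains. Preprint, 2025.
\bibitem{PS26} F.~Pedrotti and J.~Salez. The local product condition implies cutoff. Preprint, 2026.
\bibitem{Salez} J.~Salez. Cutoff for non-negatively curved Markov chains. \emph{J. Eur. Math. Soc.} 26, 2024.
\bibitem{Wang} F.-Y. Wang. Logarithmic Sobolev inequalities on noncompact Riemannian manifolds. \emph{Probab. Theory Related Fields} 109, 1997.
\end{thebibliography}

\end{document}
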